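# Kloosterman Integrals and Symmetric Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the fundamental lemma of Jacquet and Ye for every split simply connected group over a local field of odd positive characteristic, for the full spherical Hecke algebra and all orbits in the open cell. For the unit element we obtain it for every unramified reductive group. The lemma was previously known for $GL_n$. We show that the involution of the Satake diagram acts on Kloosterman cohomology by a sign, and we reduce this statement to rank one.

## 1. Introduction

**1.1.** Lusztig's total positivity [Lu] rests on a computation in $SL_2$. The product $y(b)x(c)$ can be rewritten in the opposite order exactly when $1+bc\neq0$, which always holds for positive parameters. Bao [Ba] carried this principle over to symmetric spaces. He normalizes the involution so that it commutes with the diagram involution $\tau$, finds the exchange relations in real rank one, and deduces that the totally nonnegative part never leaves the open Borel orbit.

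Over a local field, integral points of the open orbit do leave it after reduction. Kloosterman integrals measure how this happens. For a group viewed as a symmetric space, the underlying varieties are made of Mirković–Vilonen cycles, which are indexed by tropical points of Lusztig's positive structure [Ka].

The involution $\tau$ also acquires an arithmetic role, since twisting Frobenius by $\tau$ gives a second form of the symmetric space. The basic comparison between the two forms is the fundamental lemma of Jacquet and Ye [JY]. The purpose of this paper is to prove it in all types.

**1.2.** Let $k=\mathbb F_q$ with $q$ odd, $\mathcal O=k[[t]]$ and $F=k((t))$. Let $E/F$ be the unramified quadratic extension, with conjugation $x\mapsto\bar x$. Fix a nontrivial additive character $\psi$ of $k$, and put $\psi_F(c)=\psi(\operatorname{res}c\,dt)$.

Let $G$ be a connected reductive group over $k$, with a Frobenius-stable pinning $(T,U^\pm,x_i,y_i)_{i\in I}$. The transposition $g\mapsto g^{\mathsf T}$ is the anti-involution fixing $T$ pointwise and exchanging $x_i(c)$ with $y_i(c)$. Let $\chi_i:U^\pm\to\mathbb G_a$ be the simple root coordinates, and let $\chi=\sum_i\chi_i$.

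Regard $G$ as a symmetric space of $G\times G$, as in [Ba, §3.2]. Then $\tau$ acts on $G$ by transposition, and the twisted form has rational points
$$X(F)=\{x\in G(E)\mid \bar x^{\mathsf T}=x\}.$$
For $GL_n$ these are the nondegenerate Hermitian matrices. Put $X(\mathcal O)=X(F)\cap G(\mathcal O_E)$. For $a\in T(F)$, the two Kloosterman integrals are
$$I(f,a)=\int_{U^-(F)\times U^+(F)}f(u^-au^+)\,\psi_F\big(\chi(u^-)+\chi(u^+)\big)\,du^-du^+,$$
$$J(\Phi,a)=\int_{U^+(E)}\Phi(\bar u^{\mathsf T}au)\,\psi_F\big(\chi(u)+\overline{\chi(u)}\big)\,du .$$
All Haar measures give volume one to the integral points.

An element $f'$ of the spherical Hecke algebra of $G(E)$ defines a function on $X(F)$ by
$$\Phi_{f'}(x)=\int_{G(E)}f'(g)\,\mathbf 1_{X(\mathcal O)}\big((\bar g^{\mathsf T})^{-1}xg^{-1}\big)\,dg .$$
For split $G$, its base change $\mathrm{bc}(f')$ is the spherical function on $G(F)$ whose Satake transform is $s\mapsto\widehat{f'}(s^2)$.

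**1.3.** Let $\rho$ be half the sum of the positive roots. Write $\operatorname{val}a$ for the cocharacter given by the valuation of $a$, and put $\epsilon(a)=(-1)^{\langle\rho,\operatorname{val}a\rangle}$.

**Theorem 1.** *Let $a\in T(F)$.*

1. *Let $G$ be split, semisimple and simply connected. For every $f'$ in the spherical Hecke algebra of $G(E)$,*
$$J(\Phi_{f'},a)=\epsilon(a)\,I(\mathrm{bc}(f'),a).$$
2. *For every connected reductive group $G$ over $k$,*
$$J(\mathbf 1_{X(\mathcal O)},a)=\epsilon(a)\,I(\mathbf 1_{G(\mathcal O)},a).$$
*Both integrals vanish unless $\operatorname{val}a$ lies in the coroot lattice.*
3. *Let $G$ be as in (1). The exponential sum*
$$\sum_{u\in U^+(F)/U^+(\mathcal O),\ u^{\mathsf T}au\in G(\mathcal O)}\psi_F(2\chi(u))$$
*has $l$-adic Euler characteristic equal to $\epsilon(a)$ times that of the sum $I(\mathbf 1_{G(\mathcal O)},a)$.*

The sum in (3) is the Kloosterman sum of the split symmetric space $G/K$ of [Ba], where $K$ is the fixed group of $g\mapsto(g^{\mathsf T})^{-1}$. All three statements follow from Theorem 3.1, which says that $\tau$ acts on Kloosterman cohomology by a scalar.

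**1.4.** For $GL_n$, the lemma was proved by Ngô in positive characteristic [N1, N2] and by Jacquet for $p$-adic fields [J1, J2]. It is a main local input for the study of unitary periods and quadratic base change [FLO]. Those proofs use the linear structure of matrices and an induction on $n$. To our knowledge, no proof was available for general groups.

Three ideas below are Ngô's: the formulation through the sign of $\tau$, the deformation over an affine line, and the use of two moving points for base change. Our total space is a version of the zastava spaces and generalized slices [BFN], and its phase function is of the kind studied in [BDF]. The reduction to the two highest cohomology groups of a central fibre is in the spirit of [Ga, Ly].

The new ingredient is the estimate in Proposition 3.4(3). Its proof comes down to the locus $1+bc=0$ that total positivity avoids. Combined with Artin's vanishing theorem, it replaces the matrix arguments, and no purity statement is needed.

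From [Ba] we take the setting and the principle of reduction to rank one. Its positivity theorems are not used.

**1.5.** We do not treat orbits outside the open cell, smooth transfer, or fields of characteristic zero. For the split symmetric space we obtain only the Euler characteristic. The finer comparison with metaplectic Kloosterman sums, known for $GL_n$ [Do], is not proved here.

**1.6.** Section 2 collects facts on affine Grassmannians and perverse sheaves. The sign theorem is stated in §3.1. The rank-one calculations are in §3.2 and the dimension estimates are in §3.3. We construct the deformation in §3.4, prove the sign theorem in §3.5, and deduce Theorem 1 in §3.6.

## 2. Preliminaries

### 2.1. Notation

Until §3.6, the group $G$ is split, semisimple and simply connected. Varieties are reduced and taken over $\bar k$. Sheaves have coefficients in $\overline{\mathbb Q}_l$ with $l\nmid q$. For a regular function $h$, let $\mathcal L_h$ be the pullback by $h$ of the Artin–Schreier sheaf of $\psi$.

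Put $\breve{\mathcal O}=\bar k[[t]]$ and $\breve F=\bar k((t))$. For a cocharacter $\nu$, write $|\nu|=\langle\rho,\nu\rangle\in\mathbb Z$. We write $\nu'\le\nu$ if $\nu-\nu'$ is a sum of simple coroots.

Let $\omega_i$ be the fundamental weights. Let $\Delta_i$ be the principal minors, so that $\Delta_i(u^-au^+)=\omega_i(a)$. Let $L_i$ be the Levi subgroup with simple root $\alpha_i$, and let $N_i^\pm\subset U^\pm$ be the unipotent radicals of the corresponding parabolic subgroups. The open set $N_i^-L_iN_i^+$ is the locus where $\prod_{j\ne i}\Delta_j\neq0$.

For dominant $\eta$, put $G_\eta=G(\breve{\mathcal O})t^{-\eta}G(\breve{\mathcal O})$. Its closure is the union of the $G_{\eta'}$ with $\eta'\le\eta$. Transposition preserves every $G_\eta$.

### 2.2. Semi-infinite orbits

Let $\mathrm{Gr}=G(\breve F)/G(\breve{\mathcal O})$, with base point $o$. Put $\mathrm{Gr}^\eta=G(\breve{\mathcal O})t^\eta o$ and $S_\pm^\nu=U^\pm(\breve F)t^\nu o$. The following facts are standard [MV, §3], [Zh, §5.3].

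*(a) The closure of $S_+^\nu$ is $\bigcup_{\nu'\le\nu}S_+^{\nu'}$. Its boundary is a hyperplane section for a projective embedding. The same holds for $S_-^\nu$ with the order reversed.*

*(b) If $S_+^\nu$ meets $S_-^\gamma$, then $\gamma\le\nu$. Moreover $S^0_+\cap S^0_-=\{o\}$. If $S_\pm^\nu$ meets $\overline{\mathrm{Gr}^\eta}$, then $w_0\eta\le\nu\le\eta$.*

*(c) The union $\bigcup_{n\in\mathbb Z}S_+^{\nu+n\alpha_i^\vee}$ is locally closed. The rule $ut^{\nu'}o\mapsto x_i(\chi_i(u))t^{\nu'}o$ defines a morphism $r_i$ from it to the affine Grassmannian of $L_i$. The same holds for $S_-$, with $y_i$ in place of $x_i$.*

The next lemma is the dimension argument of [MV], with attention to the case of equality.

**Lemma 2.1.** *Let $Y\subset\mathrm{Gr}$ be closed, and suppose that $Y$ meets $S_+^{\nu'}$ only for $\nu'\ge\nu_0$. Let $C\subset Y\cap S_+^\nu$ be an irreducible variety. Then $\dim C\le|\nu-\nu_0|$. If equality holds and $\nu\ne\nu_0$, then some $r_i$ is nonconstant on $C$. The same holds for $S_-$ with the order reversed.*

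*Proof.* The bound is clear if $\dim C=0$. Otherwise, by (a), the projective variety $\overline C$ meets the boundary of $S_+^\nu$ in a nonempty set of pure codimension one. A component $C_1$ of this set lies generically in some $S_+^{\nu'}$ with $\nu'<\nu$. Induction on the dimension gives
$$\dim C-1\le|\nu'-\nu_0|\le|\nu-\nu_0|-1.$$

In the case of equality, $\nu'=\nu-\alpha_i^\vee$ for some $i$. The morphism $r_i$ is then defined on $C$ and at a general point of $C_1$. It sends them to different semi-infinite orbits of $L_i$. Since $C_1\subset\overline C$, it cannot be constant on $C$. ∎

### 2.3. Satake sheaves and transposition

We recall the fusion construction [MV, §5], [Zh, §§5.4–5.6]. Let $\underline\lambda=(\lambda_1,\dots,\lambda_m)$ be dominant cocharacters, with sum $\lambda$. We allow $m=0$.

Let $\mathrm{Gr}_{\underline\lambda}\to\mathbb A^m$ be the Beilinson–Drinfeld Schubert variety for modifications of type at most $G_{\lambda_j}$ at points $z_j\in\mathbb A^1$. It has dimension $2|\lambda|+m$. Let $\mathcal H_{\underline\lambda}$ be the corresponding local Hecke stack. Let $\mathcal A$ be its intersection complex, normalized to be the constant sheaf in degree zero on the open stratum.

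*(a) The pullback of $\mathcal A[2|\lambda|+m]$ to $\mathrm{Gr}_{\underline\lambda}$ is perverse. The sheaf $\mathcal A$ factorizes over disjoint sets of points. Its restriction to the origin of $\mathbb A^m$ is the convolution*
$$\mathcal A_{\underline\lambda}=\mathcal A_{\lambda_1}*\cdots*\mathcal A_{\lambda_m}.$$

*(b) The stalks of $\mathcal A_{\underline\lambda}$ on $G_\eta$ lie in degrees at most $2|\lambda-\eta|$. The inequality is strict if $m=1$ and $\eta\ne\lambda$.*

An automorphism of $\mathcal H_{\underline\lambda}$ preserving the open stratum has a unique lift to $\mathcal A$ that is the identity there. In particular, transposition lifts to an involution $\tau$ of $\mathcal A$ over $\mathbb A^m$. By uniqueness, it is compatible with factorization and with Frobenius. We equip $\mathcal A_{\underline\lambda}$ with the restriction of $\tau$.

If $\underline\lambda=(\lambda_1,\lambda_1)$, exchanging $z_1$ and $z_2$ also lifts to $\mathcal A$. At the origin this gives the commutativity constraint $\kappa$ of $\mathcal A_{\lambda_1}*\mathcal A_{\lambda_1}$. No parity correction occurs, because all Schubert varieties have even dimension.

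Let $f_\nu$ and $f_\nu^E$ be the trace functions of $\mathcal A_\nu$ on $G(F)$ and $G(E)$. They form bases of the two Hecke algebras. If $V_\nu$ is the corresponding representation of the dual group, their Satake transforms are $q^{|\nu|}\operatorname{ch}V_\nu$ and $q^{2|\nu|}\operatorname{ch}V_\nu$.

**Lemma 2.2.** *Consider the sheaf $\mathcal A_{(\nu,\nu)}$.*

1. *The trace function of $\kappa\,\mathrm{Fr}$ on $G(F)$ is $\mathrm{bc}(f_\nu^E)$.*
2. *The trace function of $\tau\kappa\,\mathrm{Fr}$ on $X(F)$ is $\Phi_{f_\nu^E}$.*

*Proof.* Under the geometric Satake equivalence, $\kappa$ becomes the flip of $V_\nu\otimes V_\nu$. The function in (1) therefore has Satake transform
$$q^{2|\nu|}\operatorname{tr}\big(\mathrm{flip}\circ(s\otimes s)\big)=q^{2|\nu|}\operatorname{ch}V_\nu(s^2).$$
This proves (1).

For (2), recall that $\mathcal A$ is the direct image of the twisted product of two copies of $\mathcal A_\nu$ under $(g_1,g_2)\mapsto g_1g_2$. Consider the involution
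$$(z_1,z_2,g_1,g_2)\mapsto(z_2,z_1,g_2^{\mathsf T},g_1^{\mathsf T}).$$
It acts on the twisted product by exchanging the factors. The induced action on $\mathcal A$ is the identity on the open stratum. By uniqueness, it restricts to $\tau\kappa$ at the origin.

We apply the trace formula to the convolution fibre over $x\in X(F)$. The fixed points of the twisted Frobenius are the cosets $G(\mathcal O_E)g_2\subset G(E)$ such that
$$(\bar g_2^{\mathsf T})^{-1}xg_2^{-1}\in X(\mathcal O).$$
At such a point the operator exchanges two tensor factors. The composite of the two exchange maps is $\mathrm{Fr}^2$ on the stalk of $\mathcal A_\nu$ at $g_2$. So the local term is $f_\nu^E(g_2)$, and the sum of the local terms is $\Phi_{f^E_\nu}(x)$. ∎

### 2.4. Perverse estimates

*(a) If $\pi$ is affine, then $\pi_!$ preserves ${}^pD^{\ge0}$.*

This is Artin's theorem [BBD, §4.1].

*(b) Let $f$ be a base change of a representable morphism between smooth stacks whose dimensions differ by $r$, source minus target. Then $f^*[r]$ preserves ${}^pD^{\ge0}$.*

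Locally, $f$ is a smooth morphism of relative dimension $r+e$ preceded by a closed embedding defined by $e$ equations. For the zero locus $i$ of one function, $i^*[-1]$ preserves ${}^pD^{\ge0}$ by [BBD, §4.1]. This gives (b).

*(c) Let $\phi:Z\to V$ be a morphism to a vector space, and let $Z=\bigsqcup Z_\eta$ be a finite partition into locally closed sets. Let $\mathcal M$ be a complex whose stalks on $Z_\eta$ lie in degrees at most $e_\eta$. Suppose that*
$$e_\eta+2\dim C-\dim\phi(C)\le N$$
*for every irreducible $C\subset Z_\eta$. Then the set of $\xi\in V^*$ with $H^j_c(Z,\mathcal M\otimes\mathcal L_{\xi\circ\phi})\ne0$ has codimension at least $j-N$.*

Bounding the cohomology of each fibre by twice its dimension gives $\phi_!\mathcal M\in{}^pD^{\le N}$. Then (c) follows from the perverse exactness of the Fourier–Deligne transform [La, §1.3].

## 3. Kloosterman cohomology

### 3.1. The sign theorem

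For $a\in T(\breve F)$ and dominant $\eta$, define
$$Z_\eta(a)=\{(u^-,u^+)\mid u^-au^+\in G_\eta\},$$
where $u^-\in U^-(\breve{\mathcal O})\backslash U^-(\breve F)$ and $u^+\in U^+(\breve F)/U^+(\breve{\mathcal O})$. Fix $\underline\lambda$, and put
$$Z(a)=\bigsqcup_{\eta\le\lambda}Z_\eta(a).$$
This is an affine variety, by Lemma 3.5 and (3.1) below. We pull $\mathcal A_{\underline\lambda}$ back to it by the map $(u^-,u^+)\mapsto u^-au^+$.

Write
$$\operatorname{val}a+\lambda=\sum_i d_i\alpha_i^\vee,\qquad d=\sum_i d_i,$$
and put $b_i=\chi_i(u^-)$ and $c_i=\chi_i(u^+)$, regarded in $\breve F/\breve{\mathcal O}$.

The functions $\omega_i(a)$, $\omega_i(a)\chi_i(u^-)$ and $\omega_i(a)\chi_i(u^+)$ are matrix coefficients of $u^-au^+$ in the Weyl module of highest weight $\omega_i$. Their poles therefore have order at most $\langle\omega_i,\lambda\rangle$. Hence $Z(a)$ is empty unless all $d_i\ge0$, and we obtain a morphism
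$$\phi=(b,c):Z(a)\longrightarrow V=\bigoplus_i\big(t^{-d_i}\breve{\mathcal O}/\breve{\mathcal O}\big)^{2}.$$

Let $\mathcal U=\prod_i(\breve{\mathcal O}/t^{d_i})^\times$, a connected group of dimension $d$. For $\ell\in\mathcal U$, put
$$h_\ell=\sum_i\operatorname{res}\,\ell_i(b_i+c_i)\,dt,\qquad H^j(a,\ell)=H^j_c\big(Z(a),\mathcal A_{\underline\lambda}\otimes\mathcal L_{h_\ell}\big).$$
The involution $(u^-,u^+)\mapsto((u^+)^{\mathsf T},(u^-)^{\mathsf T})$ covers transposition and preserves $h_\ell$. So $\tau$ acts on $H^j(a,\ell)$.

**Theorem 3.1.** *For all $\underline\lambda$, $a$, $\ell$ and $j$, the involution $\tau$ acts on $H^j(a,\ell)$ by $(-1)^d$.*

Since $q$ is odd, we can write $a=t^\mu s^2$ with $s\in T(\breve{\mathcal O})$. The substitution $g\mapsto s^{-1}gs^{-1}$ commutes with transposition. It multiplies $b_i$ and $c_i$ by the same unit. We thus obtain $\tau$-equivariant isomorphisms
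$$Z(a)\cong Z(t^\mu),\qquad H^j(a,\ell)\cong H^j(t^\mu,\ell')\tag{3.1}$$
for some $\ell'\in\mathcal U$.

### 3.2. Rank-one calculations

Fix $i\in I$. For $x\in L_i(\breve F)$, let
$$Z^i(x)=\{(n^-,n^+)\mid n^-xn^+\in G(\breve{\mathcal O})\},$$
where $n^-\in N_i^-(\breve{\mathcal O})\backslash N_i^-(\breve F)$ and $n^+\in N_i^+(\breve F)/N_i^+(\breve{\mathcal O})$.

Conjugation shows that, up to isomorphism, $Z^i(x)$ depends only on the double coset $L_i(\breve{\mathcal O})xL_i(\breve{\mathcal O})$. Write $u^-=n^-y_i(b_i)$ and $u^+=x_i(c_i)n^+$. Then the fibre of $(b_i,c_i)$ on $Z_0(t^\mu)$ is
$$Z^i\big(y_i(b_i)\,t^\mu x_i(c_i)\big).\tag{3.2}$$

For $\beta,\gamma\in\bar k^\times$, put $x(\beta,\gamma)=y_i(\beta/t)\,t^\mu x_i(\gamma/t)$. Let $n=\langle\alpha_i,\mu\rangle$.

**Lemma 3.2.** *The elements $x(\beta,\gamma)$ all lie in one double coset of $L_i(\breve{\mathcal O})$, except those with $n=2$ and $1+\beta\gamma=0$. In the exceptional case,*
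$$x(\beta,\gamma)=p\,t^{\mu-\alpha_i^\vee}\quad\text{with }p\in L_i(\breve{\mathcal O}).$$

*Proof.* The elements $x(\beta,\gamma)$ have the same image in the abelianization of $L_i$. So their double coset is determined by their image in $PGL_2$, which is
$$\begin{pmatrix}t^n&\gamma t^{n-1}\\ \beta t^{n-1}&1+\beta\gamma t^{n-2}\end{pmatrix}.$$
The determinant is $t^n$. Outside the exceptional case, the least valuation of an entry is $\min(0,n-2)$. This proves the first claim.

In the exceptional case, $t^{\mu-\alpha_i^\vee}$ is central in $L_i$. The remaining factor is the image of the integral matrix $\left(\begin{smallmatrix}t&\gamma\\ \beta&0\end{smallmatrix}\right)\in SL_2(\breve{\mathcal O})$. ∎

**Lemma 3.3.** *Theorem 3.1 holds when $m=0$ and $d=1$.*

*Proof.* By (3.1), we may take $a=\alpha_i^\vee(t)$. For $g=u^-au^+\in G(\breve{\mathcal O})$, we have $\Delta_j(g)=1$ whenever $j\ne i$. So the components of $g$ in $N_i^-L_iN_i^+$ are integral. The $L_i$-component is
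$$\begin{pmatrix}t&tc_i\\ tb_i&t^{-1}+tb_ic_i\end{pmatrix}.$$
It is integral exactly when $b_i=\beta/t$ and $c_i=\gamma/t$ with $1+\beta\gamma=0$.

Thus $Z(a)$ is the hyperbola $\beta\gamma=-1$, and $\tau$ exchanges $\beta$ and $\gamma$. The quotient by $\tau$ is the affine line with coordinate $\beta+\gamma$. On this line $h_\ell$ is a nonzero linear function, so $H_c^*(\mathbb A^1,\mathcal L_{h_\ell})=0$. The $\tau$-invariant part of the cohomology therefore vanishes. ∎

### 3.3. Dimension estimates

**Proposition 3.4.** *Let $C\subset Z_\eta(t^\mu)$ be an irreducible variety.*

1. *We have $\dim C\le|\mu+\eta|$. If $\mu+\eta=0$, then $Z_\eta(t^\mu)$ is a single point.*
2. *If $\dim C=|\mu+\eta|>0$, then $\phi$ is nonconstant on $C$. If also $\eta=0$, then both $b$ and $c$ are nonconstant on $C$.*
3. *If $\eta=0$ and $\dim C=|\mu|\ge2$, then $\dim\phi(C)\ge2$.*

*Proof.* We first prove (1) and (2). A point $(u^-,u^+)$ is determined by the two points
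$$M^+=u^+o\in S_+^0,\qquad M^-=(u^-t^\mu)^{-1}o\in S_-^{-\mu}.$$
After shrinking $C$, we may assume that $M^+$ lies in a fixed orbit $S_-^{-\nu}$, where $\nu\ge0$. Apply Lemma 2.1 with $Y=\overline{S_-^{-\nu}}$. It shows that the points $M^+$ form a set of dimension at most $|\nu|$.

Now fix $M^+=vt^{-\nu}o$, with $v\in U^-(\breve F)$. The condition $u^-t^\mu u^+\in G_\eta$ says that
$$t^\nu v^{-1}M^-\in S_-^{\nu-\mu}\cap\mathrm{Gr}^\eta.$$
By Lemma 2.1 for $S_-$, these points form a set of dimension at most $|\mu+\eta-\nu|$. Adding the two bounds gives $\dim C\le|\mu+\eta|$.

We also have $0\le\nu\le\mu+\eta$. If $\mu+\eta=0$, this forces $\nu=0$ and $M^+=o$. So $u^+$ is trivial, and by transposition so is $u^-$. This proves (1).

Suppose that $\dim C=|\mu+\eta|>0$, so that both bounds are attained. If $\nu\ne0$, Lemma 2.1 shows that some $r_i(M^+)$ is nonconstant, which means that $c_i$ is nonconstant. If $\nu=0$, then $M^+=o$, and the same lemma applied to $M^-$ shows that some $b_i$ is nonconstant.

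When $\eta=0$, we have $M^+=M^-$ and $\nu=\mu\neq0$. So $c$ is nonconstant. Applying $\tau$ gives the same conclusion for $b$. This proves (2).

We now prove (3). Put $d=|\mu|$. By (1), we may assume that $C$ is an irreducible component of $Z_0(t^\mu)$. Suppose that $\dim\phi(C)=1$.

*(a) There is an index $i$ such that $b_j=c_j=0$ on $C$ for all $j\ne i$. At a general point of $C$, we have $b_i=\beta/t$ and $c_i=\gamma/t$ with $\beta,\gamma\in\bar k^\times$.*

Let $T_{\rm ad}$ be the adjoint torus. The connected group $T_{\rm ad}(\breve{\mathcal O})=\prod_j\breve{\mathcal O}^\times$ acts on $Z_0(t^\mu)$ by conjugation and preserves $C$. Its $j$-th factor acts on $V$ by
$$(b_j,c_j)\mapsto(s_jb_j,s_j^{-1}c_j).$$
The orbit of $(b,c)$ therefore has dimension $\sum_j\max(\text{pole order of }b_j,\ \text{pole order of }c_j)$. On $C$ this sum is at most one. By (2), neither $b$ nor $c$ vanishes identically. This proves (a).

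Fix a general pair $(\beta,\gamma)$ in the image of $C$. Let $C'$ be a component of dimension $d-1$ of the fibre of $C$ over this pair. By (3.2), we have $C'\subset Z^i(x(\beta,\gamma))$.

*(b) We are in the exceptional case of Lemma 3.2.*

Otherwise, $Z^i(x(\beta',\gamma'))\cong Z^i(x(\beta,\gamma))$ for all $(\beta',\gamma')$ in a dense open subset of $\mathbb A^2$. By (3.2), the variety $Z_0(t^\mu)$ then has fibres of dimension at least $d-1$ over a surface. This contradicts (1), and proves (b).

Write $x(\beta,\gamma)=p\,t^{\mu'}$, where $\mu'=\mu-\alpha_i^\vee$ and $p\in L_i(\breve{\mathcal O})$. The map
$$(n^-,n^+)\mapsto(p^{-1}n^-p,\ n^+)$$
embeds $C'$ in $Z_0(t^{\mu'})$. Its image has dimension $d-1=|\mu'|>0$.

On this image $c_i=0$, because $n^+\in N_i^+(\breve F)$. For $j\ne i$, the function $c_j$ is unchanged, so it vanishes by (a). Thus $c$ is constant on the image, which contradicts (2). ∎

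### 3.4. The global family

Fix $\underline\lambda$ and integers $d_i\ge0$. Put $\alpha=\sum_i d_i\alpha_i^\vee$ and $d=|\alpha|$. Let $\mathcal B\cong\mathbb A^{m+d}$ be the space of points $z_1,\dots,z_m\in\mathbb A^1$ and monic polynomials $Q_i(z)$ of degree $d_i$. Define
$$a(z)=\prod_j(z-z_j)^{-\lambda_j}\prod_i\alpha_i^\vee(Q_i(z)).$$

Let $U_1^\pm$ be the kernel of $U^\pm[[z^{-1}]]\to U^\pm$. Every element of $U^\pm((z^{-1}))$ factors uniquely, in either order, into an element of $U_1^\pm$ and an element of $U^\pm[z]$.

Let $\mathcal Y\to\mathcal B$ be the variety of elements
$$g=u^-a(z)u^+,\qquad u^\pm\in U_1^\pm,$$
such that $g$ is regular on $\mathbb A^1\setminus\{z_j\}$ and its poles are bounded by $\underline\lambda$. There is a natural map $\mathcal Y\to\mathcal H_{\underline\lambda}$. We again write $\mathcal A$ for the pullback of $\mathcal A$. Transposition acts on $(\mathcal Y,\mathcal A)$ over $\mathcal B$.

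**Lemma 3.5.**

1. *The variety $\mathcal Y$ is affine.*
2. *Each fibre of $\mathcal Y\to\mathcal B$ is the product, over $x\in\mathbb A^1$, of the varieties $Z(a)$ formed with $t=z-x$ and the $\lambda_j$ for which $z_j=x$. This is compatible with $\mathcal A$ and $\tau$.*
3. *We have $\mathcal A[2d+m]\in{}^pD^{\ge0}(\mathcal Y)$.*

*Proof.* In a faithful representation, the entries of $g$ have poles of bounded order at the $z_j$ and at infinity. After clearing denominators, $g$ lies in a finite-dimensional space of polynomial matrices.

Membership in $G$, the bound on the poles, and the equations $\Delta_i(g)=\omega_i(a(z))$ are closed conditions. The series $\omega_i(a(z))$ are invertible, so the coefficients of $u^\pm$ are regular functions on this closed set. Hence the conditions $u^\pm\in U_1^\pm$ are closed as well. This proves (1).

The elements $u^\pm$ are rational functions of $z$. They are the normalized representatives of their cosets modulo $U^\pm[z]$. Partial fractions, applied along a filtration of $U^\pm$ with additive quotients, identify such a coset with the collection of its local cosets at the points $x\in\mathbb A^1$. The conditions on $g$ are local, and $\mathcal A$ factorizes. This proves (2).

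For (3), we use the modular description of slices from [BFN, §2]. Glue the trivial bundles on $\mathbb A^1$ and on $\mathbb P^1\setminus\{z_j\}$ by $g$. The resulting bundle $\mathcal P$, with its second trivialization, is a point of $\mathrm{Gr}_{\underline\lambda}$.

The standard $B^-$-reduction on $\mathbb A^1$ reads $(u^+)^{-1}B^-$ in the second trivialization. So it extends to infinity, where it takes the value $B^-$. Its line bundle of weight $\omega_i$ has degree
$$\deg\Delta_i(g)=\langle\omega_i,\alpha-\lambda\rangle.$$

Conversely, take a point of $\mathrm{Gr}_{\underline\lambda}$ and a reduction with these degrees and this value at infinity. Trivializing the reduction over $\mathbb A^1$ recovers $g$ up to left multiplication by $B^-[z]$. Exactly one representative has the required form. Thus, up to nilpotents,
$$\mathcal Y=\mathrm{Gr}_{\underline\lambda}\times_{\mathrm{Bun}'_G}\mathrm{Bun}'_{B^-},$$
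where the primes denote a trivialization at infinity and the degree of the $B^-$-bundle is fixed.

Both stacks are smooth. By Riemann–Roch, their dimensions differ by
$$\deg(\mathfrak g/\mathfrak b^-)_{\mathcal P}=2|\alpha-\lambda|.$$
Now (3) follows from §2.3(a) and §2.4(b). ∎

### 3.5. Proof of the sign theorem

We prove Theorem 3.1 by induction on $d+m$.

If $d=0$ and $m\le1$, Proposition 3.4(1) shows that $Z(a)$ is a single point of the open stratum. There $\tau$ acts trivially. The case $d=1$, $m=0$ is Lemma 3.3. We therefore assume that $d+m\ge2$. Put
$$\mu=\alpha-\lambda,\qquad N=2d+m-2.$$

*(a) The set of $\ell\in\mathcal U$ with $H^j(t^\mu,\ell)\ne0$ has codimension at least $j-N$.*

We check the hypothesis of §2.4(c) for the strata $Z_\eta(t^\mu)$. By Proposition 3.4(1), each has dimension at most $d-|\lambda-\eta|$.

- If $m\ge2$, this bound and §2.3(b) give $e_\eta+2\dim C\le2d\le N$.
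- If $m=1$, then $d\ge1$ and $N=2d-1$. For $\eta\neq\lambda$, use the strict inequality in §2.3(b). For $\eta=\lambda$, use Proposition 3.4(2).
- If $m=0$, then $d\ge2$ and $N=2d-2$. The bound is clear for $\dim C<d$. For $\dim C=d$, it is Proposition 3.4(3).

So the codimension estimate holds in $V^*$. The residue pairing identifies $\mathcal U\times\mathcal U$ with an open subset of $V^*$. Conjugation by $T_{\rm ad}(\breve{\mathcal O})$ shows that the cohomology at $(\ell s,\ell s^{-1})$ is isomorphic to $H^j(t^\mu,\ell)$. Since $q$ is odd, the map $(\ell,s)\mapsto(\ell s,\ell s^{-1})$ is an étale isogeny of $\mathcal U\times\mathcal U$. This proves (a).

Let $\mathcal B'\to\mathcal B$ parametrize in addition polynomials $\ell_i(z)$ of degree less than $d_i$ and coprime to $Q_i$. It is smooth of relative dimension $d$. Let $\pi:\mathcal Y\times_{\mathcal B}\mathcal B'\to\mathcal B'$ be the projection.

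Let $h$ be the coefficient of $z^{-1}$ in
$$\sum_i\ell_i\big(\chi_i(u^-)+\chi_i(u^+)\big).$$
This is a $\tau$-invariant regular function. On each fibre, it is the sum of the residues at the finite points.

Put $\mathcal K=\pi_!(\mathcal A\otimes\mathcal L_h)$. Let $\mathcal K^-$ be the direct summand on which $\tau$ acts by $-(-1)^d$. By Lemma 3.5 and §2.4(a),
$$\mathcal K^-[3d+m]\in{}^pD^{\ge0}(\mathcal B').\tag{3.3}$$

Let $D\subset\mathcal B'$ be the closed set where all the $z_j$ and all the roots of the $Q_i$ coincide. Its points are parametrized by $\mathbb A^1\times\mathcal U$. By translation, the stalks of $\mathcal K$ on $D$ are the groups $H^j(t^\mu,\ell)$.

*(b) The complex $\mathcal K^-$ is supported on $D$.*

At a point outside $D$, Lemma 3.5(2) and the Künneth formula express the stalk of $\mathcal K$ as a tensor product of local Kloosterman cohomology groups. Each local factor has a smaller value of $d+m$, and the local values of $d$ add up to $d$. The involution $\tau$ acts on each factor separately. By induction, it acts on the product by $(-1)^d$. This proves (b).

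Suppose that $\mathcal K^-\ne0$. Let $W$ be an irreducible component of its support, and choose $j$ such that $\mathcal H^j(\mathcal K^-)$ is nonzero at a general point of $W$. By (3.3),
$$\dim W\ge3d+m-j.$$
On the other hand, (a) and (b) give
$$\dim W\le1+d-(j-N)=3d+m-j-1.$$
This is a contradiction, so $\mathcal K^-=0$. Its stalks on $D$, together with (3.1), give the theorem. ∎

### 3.6. Proof of the main theorem

We prove Part (1). By linearity, we may take $f'=f_\nu^E$. Let $\underline\lambda=(\nu,\nu)$ and $\ell=1$. Since $a\in T(F)$, the variety $Z(a)$ is defined over $k$. The Grothendieck trace formula and Lemma 2.2(1) give
$$I(\mathrm{bc}(f'),a)=\sum_j(-1)^j\operatorname{tr}\big(\kappa\,\mathrm{Fr},H^j(a,1)\big).$$

The map $\tau\,\mathrm{Fr}$ is the Frobenius of another $k$-structure on $Z(a)$. Its fixed points are the pairs $(\bar u^{\mathsf T},u)$ in $Z(a)$ with $u\in U^+(E)/U^+(\mathcal O_E)$. At such a point, $h_1$ is the residue of $\chi(u)+\overline{\chi(u)}$. By Lemma 2.2(2),
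$$J(\Phi_{f'},a)=\sum_j(-1)^j\operatorname{tr}\big(\tau\kappa\,\mathrm{Fr},H^j(a,1)\big).$$
Theorem 3.1 says that $\tau=(-1)^d$ on these groups. Here $d=|\operatorname{val}a|+2|\nu|$, so $(-1)^d=\epsilon(a)$. This proves Part (1).

We prove Part (2). Define $Z_0(a)$ for the reductive group $G$ as in §3.1. Transposition and $\chi$ are defined over $k$. So the two integrals are the alternating traces of $\mathrm{Fr}$ and $\tau\,\mathrm{Fr}$ on $H_c^*(Z_0(a),\mathcal L_{h_1})$.

If $Z_0(a)$ is nonempty, then $t^{\operatorname{val}a}o$ lies in the neutral component of the affine Grassmannian. Hence $\mu=\operatorname{val}a$ is in the coroot lattice. Over $\bar k$, the substitution (3.1) replaces $a$ by $t^\mu$.

The simply connected cover of the derived group is finite over $G$ and has the same groups $U^\pm$. A point of this cover is integral exactly when its image is integral. So it has the same variety $Z_0(t^\mu)$. Theorem 3.1 with $m=0$ now gives Part (2).

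We prove Part (3). Take $m=0$ and $\ell=1$. The fixed locus of $\tau$ is
$$Z(a)^\tau=\{u\in U^+(\breve F)/U^+(\breve{\mathcal O})\mid u^{\mathsf T}au\in G(\breve{\mathcal O})\}.$$
On it, $h_1=2\operatorname{res}\chi(u)\,dt$.

Let $\widetilde Z$ be the Artin–Schreier cover $y^q-y=h_1$ of $Z(a)$. The involution $\tau$ lifts to $\widetilde Z$ by fixing $y$, and its order is prime to $q$. By [DL, Theorem 3.2], for every translation $e\in k$,
$$\operatorname{tr}\big(\tau e,H_c^*(\widetilde Z)\big)=\operatorname{tr}\big(e,H_c^*(\widetilde Z^\tau)\big),$$
where the traces are alternating.

Taking isotypic parts, the Euler characteristic of $(Z(a)^\tau,\mathcal L_{h_1})$ is the alternating trace of $\tau$ on $H^*(a,1)$. By Theorem 3.1, this is $\epsilon(a)$ times the Euler characteristic of $(Z(a),\mathcal L_{h_1})$. ∎
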